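# Seeley's theorem and Weyl's law with remainder for maximally hypoelliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\ge 0$ be a maximally hypoelliptic differential operator of any order, with smooth coefficients, on a vector bundle over a closed manifold. Assume that the underlying filtration by vector fields is equiregular, or real analytic with arbitrary singularities. We prove that $\operatorname{Tr}(BP^{-z})$ is meromorphic on $\mathbb C$ for every differential operator $B$, and that $P$ satisfies a Weyl law with a power-saving remainder. For equiregular filtrations the saving is explicit. For locally homogeneous filtrations, which include contact structures in every dimension, we obtain the analogue of Hörmander's sharp remainder.

## 1. Introduction

### Setting

Let $M$ be a closed connected $n$-manifold with a smooth positive density, and let $E\ne0$ be a Hermitian vector bundle over $M$. A *filtration of depth $r$* is a chain
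$$0=\mathcal F^0\subset\mathcal F^1\subset\dots\subset\mathcal F^r=\operatorname{Vect}(M)$$
of locally finitely generated $C^\infty(M)$-modules with $[\mathcal F^i,\mathcal F^j]\subset\mathcal F^{i+j}$.

A local *generating system* consists of real vector fields $X_1,\dots,X_{n_0}$ with integer weights $1\le w_j\le r$, whose iterated brackets of total weight $\le i$ generate $\mathcal F^i$. Thus a filtration is an invariant form of a system of weighted Hörmander vector fields. We call it:

* *equiregular* if each $\mathcal F^i$ consists of the sections of a subbundle. We then put $Q=\sum_i i\operatorname{rank}(\mathcal F^i/\mathcal F^{i-1})$.
* *locally analytic* if near each point some generating system is real analytic in some smooth chart.
* *locally homogeneous* if each point is the origin of coordinates $y$ in which some generating system satisfies $[X_j,A]=w_jX_j$, where $A=\sum a_iy_i\partial_{y_i}$ with positive integers $a_i$.

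Homogeneous vector fields are polynomial, so the third condition implies the second. By their normal forms, contact, quasi-contact and Engel structures are locally homogeneous. So are structures locally modelled on the Grushin fields $\partial_x,\ x^k\partial_y$ or the Martinet fields $\partial_x,\ \partial_y+x^2\partial_z$. These conditions concern only the filtration, and place no restriction on a metric.

Write $|\alpha|$ for the weight of a word $X^\alpha$ in the generators. Let $\mathrm{Diff}^b$ be the space of operators on $E$ that are locally $\sum_{|\alpha|\le b}a_\alpha X^\alpha$ with smooth matrix coefficients.

Throughout, $P\in\mathrm{Diff}^m$, $m\ge1$, is symmetric, nonnegative and *maximally hypoelliptic*: for every $k\geq 1$,
$$u\in L^2,\quad P^ku\in L^2\quad\Longrightarrow\quad Bu\in L^2\ \text{ for all }B\in\mathrm{Diff}^{km}.\tag{1}$$
By Androulidakis, Mohsen and Yuncken [AMY], this holds whenever the Helffer–Nourrigat principal symbol of $P$ is injective. Examples are sub-Laplacians and nonnegative Rockland operators, such as the Rumin Laplacians.

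By (1), $L^2$ solutions of $Pu=\pm iu$ are smooth, so $P$ is essentially self-adjoint. The closed graph theorem gives
$$\|Bu\|\le C\|(1+P)^ku\|\qquad(B\in\mathrm{Diff}^{km}).\tag{2}$$
Every differential operator lies in some $\mathrm{Diff}^b$, so $(1+P)^{-k}$ is trace class for large $k$. Let $N(\lambda)$ count the eigenvalues $\le\lambda$. Set $P^{-z}=0$ on $\ker P$, and put $\zeta(z)=\operatorname{Tr}P^{-z}$.

### Previous results

For elliptic operators, Seeley [Se] continued $\zeta$ meromorphically. Hörmander [Hö] proved $N(\lambda)=c\lambda^{n/m}+O(\lambda^{(n-1)/m})$ in the scalar case. The best hypoelliptic results I know are the following.

* **Equiregular filtrations.** Métivier [Mé] proved $N(\lambda)\sim c\lambda^{Q/2}$ for sub-Laplacians. Dave and Haller [DH], extending work of Beals–Greiner–Stanton and Ponge, obtained the heat expansion, the continuation of $\zeta$, and $N(\lambda)\sim c\lambda^{Q/m}$ for Rockland operators. These results give no rate of convergence.
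* **Singular filtrations.** For sub-Laplacians, Fefferman and Phong [FP] determined $N(\lambda)$ up to constants. Colin de Verdière, Hillairet and Trélat [CHT, Theorem II.2] obtained the heat trace expansion and $N(\lambda)\sim c\lambda^\gamma\log^k\lambda$ for the scalar sub-Laplacian of a real analytic sub-Riemannian structure.
* **General maximally hypoelliptic operators.** A description of the leading term of the heat kernel is announced in [AMY]. A difficulty for Seeley's method is that the parametrix is not known to belong to the calculus; see the remarks after the main theorem of [Mo].
* **Hörmander's remainder.** Apart from models with explicit spectra, it is known for sub-Laplacians in the three-dimensional contact case, from Melrose's work on symplectic characteristics of codimension two [Me], and in the four-dimensional quasi-contact case (Savale [Sa]).

### New results

**Theorem A.** *Let $\mathcal F$ be equiregular or locally analytic. There are integers $\nu,\kappa\ge1$, depending only on $\mathcal F$, such that for every $B\in\mathrm{Diff}^b$ the function $\operatorname{Tr}(BP^{-z})$ extends meromorphically to $\mathbb C$. Its poles lie in $(m\nu)^{-1}\mathbb Z$ and have order at most $\kappa$. It grows at most polynomially as $|\operatorname{Im}z|\to\infty$ in each vertical strip. Moreover,*
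$$\operatorname{Tr}(Be^{-tP})\sim\sum_{j\ge j_0}\sum_{i=0}^{\kappa}a_{ji}\,t^{j/(m\nu)}\log^it\qquad(t\downarrow0).$$
*In the equiregular case the poles are simple and lie in $(Q+b-\mathbb N_0)/m$.*

**Theorem B.** *Under the same hypotheses there are a rational $\gamma>0$, a nonzero polynomial $q$, and $\delta>0$ such that*
$$N(\lambda)=\lambda^\gamma q(\log\lambda)+O(\lambda^{\gamma-\delta}).$$
*The numbers $m\gamma$ and $\deg q$ depend only on $\mathcal F$.*

**Theorem C.** *(i) If $\mathcal F$ is equiregular of depth $r$, then*
$$N(\lambda)=c\lambda^{Q/m}+O\big(\lambda^{(Q-1/r)/m}\big),\qquad c>0.$$
*(ii) If $\mathcal F$ is locally homogeneous, then*
$$N(\lambda)=\sum_{\beta\ge\gamma-1/m}\operatorname*{Res}_{z=\beta}\frac{\lambda^z\zeta(z)}z+O\big(\lambda^{-1/m}N(\lambda)\big).$$
*In particular, $N(\lambda)=c\lambda^{Q/m}+O(\lambda^{(Q-1)/m})$ on all closed contact, quasi-contact and Engel manifolds.*

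The new content of Theorem A is the singular case, beyond sub-Laplacians. The remainder estimates in Theorems B and C are, to my knowledge, new in this generality even for sub-Laplacians.

Some hypothesis on $\mathcal F$ is necessary, since [CHT] gives smooth structures with exotic Weyl laws. Round spheres show that C(ii) cannot be improved for the whole class. I do not claim that C(i) is optimal when $r>1$.

### Method

The starting point is the approach of Ammann, Lauter, Nistor and Vasy [ALNV] to complex powers on non-compact spaces. They prescribe a quantization map and a Fréchet space of regularizing operators that is stable under inversion. They control the unknown part of a resolvent by sandwiching it with regularizing operators in an abstract Sobolev scale.

Their axioms do not hold here, but we adapt these ideas. Our non-compact space is a free nilpotent group, and our regularizing space is its Schwartz space. The lift of $P$ to this group need not be hypoelliptic. We therefore add a small term of higher order, which makes the Schwartz space stable under resolvents at polynomial cost (Lemma 4). A sandwich identity then removes that term to arbitrary accuracy (Lemma 5). No parametrix for $P$ itself is needed.

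## 2. The Sobolev scale

For $0<h\le1$ and $B\in\mathrm{Diff}^b$, write $B_h=h^bB$. Put $R=(1+P_h)^{-1}$, and let $\mathcal H^s$ be the Hilbert space with norm $\|R^{-s/m}u\|$. All bounds below are uniform in $h$.

**Lemma 1.** *For $B\in\mathrm{Diff}^b$ and $s\in\mathbb R$, the operator $B_h:\mathcal H^{s+b}\to\mathcal H^s$ is bounded.*

*Proof.* Let $\Pi_l$ be the spectral projection of $1+P$ for $[2^{lm},2^{(l+1)m})$. For smooth $u$, Hölder's inequality in the spectral representation of the Friedrichs extension of $B^*B$ gives
$$\|Bu\|\le\|u\|^{1-1/(2m)}\|(B^*B)^mu\|^{1/(2m)}.$$
With (2), this gives $\|B\Pi_l\|\le C2^{lb}$. Applying this bound to $(1+P)^jB$ and $(1+P)^jB^*$, we get
$$\|\Pi_iB\Pi_l\|\le C_j2^{lb}2^{-j|i-l|}\qquad\text{for all }j.$$
On the range of $\Pi_l$, the $\mathcal H^s$ norm is comparable to $(1+h2^l)^s$ times the $L^2$ norm. Schur's test finishes the proof. ∎

We write $\|\cdot\|_1$ for the trace norm. The letter $D$ denotes a large exponent depending only on $P$ and a finite atlas. For $\psi\in C_c^\infty(\mathbb R)$ we have $\|\psi(P_h)\|_1\le C_\psi h^{-D}$.

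## 3. A space of regularizing operators

Fix a chart $U$ with a unitary trivialization of $E$ and a generating system. In the analytic case take this system analytic. In the equiregular case take a frame adapted to $\mathcal F$, so that $n_0=n$.

Let $\mathfrak g$ be the free Lie algebra on generators $e_1,\dots,e_{n_0}$ of weights $w_j$, modulo all terms of weight $>r$. It is a group under the Campbell–Hausdorff product $*$. Extend the generators to a basis $e_1,\dots,e_{n_1}$ of iterated brackets, of weights $w_i$, and let $X_i$ be the corresponding brackets on $U$.

Let $\delta_t$ be the dilations of $\mathfrak g$ and $\widehat X_j$ its left-invariant fields. Put
$$Q_1=\sum_{i\le n_1}w_i,\qquad d=2\cdot r!,\qquad |v|=\Big(\sum_i v_i^{d/w_i}\Big)^{1/d}.$$
A smooth function has *order $\ge p$* if its Taylor series at $0$ contains only monomials $v^\beta$ of weight $[\beta]=\sum\beta_iw_i\ge p$.

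Set $\Phi(x,v)=\exp(v\cdot X)x$, where $v\cdot X=\sum v_iX_i$. Choose a small $U_0\Subset U$ and a small ball $\Omega=\{|v|<c\}$ such that, near the closure of $U_0\times\Omega$, the map $\Phi$ takes values in $U$ and is a submersion in $v$. Fix $\varphi\in C_c^\infty(U_0)$, and fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$.

Let $\mathcal S$ be the Fréchet space of smooth matrix functions $k(x,u)$ that are supported in $x\in\operatorname{supp}\varphi$ and are Schwartz in $u\in\mathfrak g$, together with all their $x$-derivatives. The symbol $\|k\|_{\mathcal S}$ denotes a continuous seminorm, which may change from line to line. Define
$$\mathrm{Op}_h(k)f(x)=\int\chi(\delta_hu)\,k(x,u)\,f(\Phi(x,\delta_hu))\,du .$$
Since $\Phi$ is a submersion in $v$, this operator has a smooth kernel.

Given $B=\sum_{|\alpha|\le b}a_\alpha X^\alpha$ on $U$, put $\widehat B=\sum_{|\alpha|=b}a_\alpha(x)\widehat X^\alpha$, with $x$ as a parameter. Operators in the variable $u$ act on $k$ from the right by transposition: $\int(k\cdot T)f\,du=\int k\,Tf\,du$.

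The next lemma is a form of Rothschild–Stein lifting [RS].

**Lemma 2.** *For $B\in\mathrm{Diff}^b$ there are differential operators $B^{(j)}$ in $u$, with coefficients polynomial in $u$ and smooth in $x$, such that $B^{(0)}=\widehat B$ and, for every $J\ge0$,*
$$\Big\|\mathrm{Op}_h(k)B_h-\sum_{j<J}h^j\,\mathrm{Op}_h(k\cdot B^{(j)})\Big\|_1\le h^{J-D}\|k\|_{\mathcal S}.$$

*Proof.* The Taylor series in $(t,v)$ of $f(\exp(tX_j)\Phi(x,v))$ is $e^{v\cdot X}e^{tX_j}f(x)$. That of $f(\Phi(x,v*te_j))$ is $e^{(v*te_j)\cdot X}f(x)$. If $t$ is given weight $w_j$, the Campbell–Hausdorff formula shows that the two series agree through weight $r$.

Differentiating at $t=0$, we find that $(X_jf)\circ\Phi-\widehat X_j(f\circ\Phi)$ has order $\ge r+1-w_j$ in $v$. Apply this to coordinate functions, and use a smooth right inverse of $\partial_v\Phi$. We obtain
$$(X_jf)\circ\Phi=\Big(\widehat X_j+\sum_ia_{ji}(x,v)\partial_{v_i}\Big)(f\circ\Phi),$$
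with $a_{ji}$ of order $\ge r+1-w_j$.

Substitute $v=\delta_hu$ and multiply by $h^{w_j}$. The coefficient of $\partial_{u_i}$ in the correction becomes $h^{w_j-w_i}a_{ji}(x,\delta_hu)$. Since $w_i\le r$, this is a finite sum of terms $h^lu^\beta a(x,\delta_hu)$ with $l\ge1$ and $a$ smooth.

Thus $B_h$ lifts to a differential operator in $u$ that equals $\widehat B$ at $h=0$, and whose coefficients are sums of such terms with $l\ge0$. Their Taylor coefficients in $h$ are polynomial in $u$. Their Taylor remainders, with all derivatives, are $O(h^J)$ times a polynomial in $u$.

Now integrate by parts. Terms in which $\chi(\delta_hu)$ is differentiated are $O(h^\infty)$, since $k$ is Schwartz. The error operator is therefore
$$f\mapsto\int k'(x,u)f(\Phi(x,\delta_hu))\,du,$$
where $k'$ is supported in $\operatorname{supp}\varphi\times\delta_{1/h}\operatorname{supp}\chi$ and each derivative of $k'$ is bounded by $h^J\|k\|_{\mathcal S}$. The trace norm is controlled by a fixed number of derivatives of the Schwartz kernel, so returning to the variable $v$ costs only a fixed power $h^{-D}$. ∎

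We need a standard fact about the equiregular case. Let $y$ be the coordinates $y\mapsto\exp(\sum_{j\le n}y_jX_j)x$, with $y_j$ of weight $w_j$. Then
$$f\text{ has order}\ge p\text{ in }y\iff X^\alpha f(x)=0\ \text{ whenever }|\alpha|<p.\tag{3}$$
Indeed, the derivatives $\partial_y^\beta f(0)$ are the symmetrized words in the $X_j$ applied to $f$ at $x$. By the bracket relations, every word is a $C^\infty$-combination of symmetrized words of no larger weight.

**Lemma 3.** *There are integers $\nu,\kappa$, independent of $k$, with the following property. For $K\notin\nu^{-1}\mathbb Z$, let $V_K$ be the span of the functions*
$$h^\alpha\log^ih,\qquad \alpha\in\nu^{-1}\mathbb Z,\quad -Q_1\le\alpha<K,\quad 0\le i<\kappa.$$
*Then $\operatorname{Tr}\mathrm{Op}_h(k)=g(h)+O(h^K\|k\|_{\mathcal S})$ for some $g\in V_K$. In the equiregular case one can take $\nu=\kappa=1$ and replace $Q_1$ by $Q$.*

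*Proof.* The set $Z=\{(x,v):\Phi(x,v)=x\}$ is a submanifold of dimension $n_1$. It carries the smooth Leray density $d\varsigma=\delta(\Phi(x,v)-x)\,dx\,dv$, and
$$\operatorname{Tr}\mathrm{Op}_h(k)=h^{-Q_1}\int_Z\chi(v)\operatorname{tr}k(x,\delta_{1/h}v)\,d\varsigma.\tag{4}$$

*Equiregular case.* Write $v=(v',v'')$, where $v'$ consists of the first $n$ coordinates. By (3),
$$y_j(\Phi(x,v))=v_j+\Theta_j(x,v),$$
where $\Theta_j$ has order $\ge w_j$ and vanishes when $v''=0$. So, for small $\Omega$, the manifold $Z$ is a graph $v'=\xi(x,v'')$ with $\xi(x,0)=0$.

Each $\xi_j$ has order $\ge w_j$. Suppose not, and among the failing indices choose $j$ with $\xi_j$ of least order. Consider the equation $\xi_j=-\Theta_j(x,\xi,v'')$. Monomials on the right with no failing variable have order $\ge w_j$. The others contain both a failing variable and a factor from $v''$, so their order exceeds that of $\xi_j$. This is a contradiction.

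After the substitution $v''=\delta_hu''$, (4) becomes
$$h^{-Q}\int a(x,\delta_hu'')\operatorname{tr}k\big(x,\delta_{1/h}\xi(x,\delta_hu''),u''\big)\,dx\,du'',\qquad a\in C_c^\infty.$$
The integral is smooth in $h\in[0,1]$, with derivatives bounded by seminorms of $k$.

*Analytic case.* We use the method of Atiyah [At] and Bernstein–Gelfand. The manifold $Z$ is analytic. A component on which $v\equiv0$ contributes a multiple of $h^{-Q_1}$.

On the other components, apply Hironaka's theorem, in the form stated in [At], to the analytic function $|v|^d$. Locally on $Z$ there is a proper analytic map from a manifold, which is an isomorphism off $\{v=0\}$, under which $|v|^d$ becomes a unit times a monomial $y^a$ in suitable charts. Finitely many such charts suffice, by compactness.

Use a partition of unity, split each chart into orthants, and substitute $y_l=\pm s_l^d$ with $s_l\ge0$. The Jacobian has constant sign on each open orthant, so the pulled-back density is smooth on the closed orthant. Also $|v|=e(s)s^a$ with $e$ smooth and positive.

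Since $|v_i|\le|v|^{w_i}$, the analytic function $v_i$ is divisible by $\prod_ly_l^{\lceil a_lw_i/d\rceil}$. Hence $\delta_{1/|v|}v$ is a smooth function of $s$ with values in the unit sphere. It follows that (4) is $h^{-Q_1}$ times a finite sum of integrals
$$I(h)=\int_{[0,\infty)^{n_1}}F(s,s^a/h)\,ds.$$
Here $F(s,t)$ is smooth, compactly supported in $s$, Schwartz in $t\ge0$, and depends continuously on $k$.

For small negative $\operatorname{Re}z$,
$$\int_0^\infty I(h)h^{z-1}\,dh=\int s^{az}\Big(\int_0^\infty F(s,t)t^{-z-1}\,dt\Big)ds .$$
The inner integral is holomorphic for $\operatorname{Re}z<0$ and smooth in $s$. It is rapidly decreasing in $\operatorname{Im}z$, as are its $s$-derivatives.

Integration by parts in the $s_l$ continues the right side to $\operatorname{Re}z<0$, again with rapid decrease. The poles lie at the points $-j/a_l$ with $j\ge1$ and $a_l\ne0$, and have order at most $n_1$. Mellin inversion and a shift of contour to the left prove the lemma. ∎

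## 4. Regularization

Fix a multiple $\ell>m$ of $d$, and a real $\varphi_1\in C_c^\infty(U)$ equal to $1$ on $U_0$. Put
$$L=\sum_{j\le n_0}\big(\varphi_1X_j^{\ell/(2w_j)}\big)^*\big(\varphi_1X_j^{\ell/(2w_j)}\big)\in\mathrm{Diff}^\ell .$$
For $0<\eta\le1$, let $P_{h,\eta}$ be the Friedrichs extension of $P_h+\eta L_h$.

Write $P$ on $U$ as the average of any local expression and its formal adjoint. Then $\widehat P$ is symmetric on $\mathfrak g$ for each $x$, although it need not be positive or hypoelliptic. Put
$$\widehat P_\eta=\widehat P+\eta\widehat L,\qquad \widehat L=\sum_{j\le n_0}(-1)^{\ell/(2w_j)}\widehat X_j^{\ell/w_j}.$$

The operator $\widehat L$ is a positive Rockland operator. We use the following known consequences ([HN]; [FR, Chapter 4]). Each $\widehat L^j$ is essentially self-adjoint on the Schwartz space, and
$$\|\widehat X^\alpha f\|\le C(\|\widehat L^jf\|+\|f\|)\qquad(|\alpha|\le j\ell).\tag{5}$$

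**Lemma 4.** *For nonreal $z$ in a bounded set, $k\mapsto k\cdot(\widehat P_\eta-z)$ is invertible on $\mathcal S$. Each seminorm of $k\cdot(\widehat P_\eta-z)^{-1}$ is at most $(\eta|\operatorname{Im}z|)^{-C}\|k\|_{\mathcal S}$ for some $C$.*

*Proof.* By taking conjugate transposes, it suffices to treat the usual left action. First fix $x$. Rescaling (5) gives
$$\|\widehat X^\alpha f\|\le C(\varepsilon\|\widehat L^jf\|+\varepsilon^{-j\ell}\|f\|)\qquad(|\alpha|<j\ell,\ \ 0<\varepsilon\le1).$$
The difference $\widehat P_\eta^j-\eta^j\widehat L^j$ is symmetric and contains only words of weight $<j\ell$. By the Kato–Rellich theorem, the closure of $\widehat P_\eta^j$ is self-adjoint on $\operatorname{Dom}\widehat L^j$. It therefore equals the $j$th power of the closure of $\widehat P_\eta$. Taking $\varepsilon=c\eta^j$ gives
$$\|\widehat L^jf\|\le C\eta^{-C}(\|\widehat P_\eta^jf\|+\|f\|).$$
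Thus the resolvent preserves $\{f:\widehat X^\alpha f\in L^2\text{ for all }\alpha\}$, with bounds polynomial in $\eta^{-1}$ and $|\operatorname{Im}z|^{-1}$.

Let $f=(\widehat P_\eta-z)^{-1}g$ with $g$ Schwartz. Put $\omega=(1+|u|^d)^{1/d}$ and $\omega_{j,\varepsilon}=\chi(\delta_\varepsilon u)\omega^j$. For nonempty words, $|\widehat X^\alpha\omega_{j,\varepsilon}|\le C\omega^{j-1}$ uniformly in $\varepsilon$. We have
$$(\widehat P_\eta-z)(\omega_{j,\varepsilon}f)=\omega_{j,\varepsilon}g+[\widehat P_\eta,\omega_{j,\varepsilon}]f.$$
Induction on $j$, letting $\varepsilon\to0$ at each step, gives polynomial bounds for all $\|\omega^j\widehat X^\alpha f\|$. These seminorms define the Schwartz topology.

Derivatives in $x$ are handled by iterating
$$\partial_x(\widehat P_\eta-z)^{-1}=-(\widehat P_\eta-z)^{-1}(\partial_x\widehat P)(\widehat P_\eta-z)^{-1}.\qquad∎$$

We shall use the Helffer–Sjöstrand formula [DS, Chapter 8]. For self-adjoint $S$ and $\psi\in C_c^\infty(\mathbb R)$,
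$$\psi(S)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde\psi(z)\,(S-z)^{-1}\,d^2z.\tag{6}$$
Here $\tilde\psi$ is an extension of $\psi$, supported near $\operatorname{supp}\psi$, with $\bar\partial\tilde\psi=O(|\operatorname{Im}z|^\infty)$.

**Lemma 5.** *For $\psi\in C_c^\infty(\mathbb R)$, $J\ge1$ and $0<\eta\le1/J$,*
$$\Big\|\psi(P_h)-\sum_{j=1}^J(-1)^{j-1}\binom Jj\psi(P_{h,j\eta})\Big\|\le C\eta^J,$$
*uniformly in $h$.*

*Proof.* Suppose $\operatorname{Re}z<a$ on $\operatorname{supp}\tilde\psi$. Choose a real $\theta\in C_c^\infty(\mathbb R)$ with $t+\theta(t)^2\ge a+1$ for $t\ge0$. Put
$$\Theta=\theta(P_h),\qquad G_\eta=(P_{h,\eta}-z)^{-1},\qquad G'_\eta=(P_{h,\eta}+\Theta^2-z)^{-1}.$$
Then
$$G_\eta=G_\eta'+(G_\eta'\Theta)(\Theta G_\eta).$$
Since $L\ge0$, the first term is holomorphic near $\operatorname{supp}\tilde\psi$, and it contributes nothing to (6).

On smooth sections, the resolvent identity gives
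$$G_\eta\Theta=\sum_{i<J}(-\eta)^iG_0(L_hG_0)^i\Theta+(-\eta)^JG_\eta(L_hG_0)^J\Theta .$$
The operator $\Theta$ maps $L^2$ boundedly into every $\mathcal H^s$, and $G_0$ has norm at most $|\operatorname{Im}z|^{-1}$ on every $\mathcal H^s$. By Lemma 1, the $i$th coefficient is $O(|\operatorname{Im}z|^{-i-1})$ on $L^2$, and the remainder is $O(\eta^J|\operatorname{Im}z|^{-J-1})$.

The same argument applies to $G'_\eta\Theta$ and, by taking adjoints, to $\Theta G_\eta$. Hence
$$\psi(P_{h,\eta})=\psi(P_h)+\sum_{0<i<J}\eta^iT_i(h)+O(\eta^J)$$
for some operators $T_i(h)$. The stated linear combination preserves the constant term and cancels the terms with $0<i<J$. ∎

## 5. Expansion of smoothed traces

Cover $M$ by finitely many sets $U_0$. Choose $\nu,\kappa,Q_1$ so that Lemma 3 holds for all of them.

**Proposition 6.** *For $B\in\mathrm{Diff}^b$ and $\psi\in C_c^\infty(\mathbb R)$ there is an asymptotic expansion*
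$$\operatorname{Tr}(B_h\psi(P_h))\sim\sum_{\alpha,i}c_{\alpha i}(\psi)\,h^\alpha\log^ih,$$
*with $\alpha,i$ as in Lemma 3. For $\psi$ supported in a fixed compact set, each coefficient and each remainder constant is at most $C\|\psi\|_{C^l}$ for some $C,l$.*

*Proof.* By a partition of unity, it suffices to expand $F(h)=\operatorname{Tr}(\varphi B_h\psi(P_h))$. Fix a large $K\notin\nu^{-1}\mathbb Z$. Let $J$ be arbitrary and $\eta\le1/J$. In what follows, **the exponent $C$ in $\eta^{-C}$ may depend on $K$, but not on $J$.** Implied constants may depend on both.

*Step 1: an approximate identity.* Choose a scalar Schwartz function $\phi$ on $\mathfrak g$ with integral $1$ and all other moments zero. Put
$$k_\eta(x,u)=\varphi(x)\eta^{-Q_1}\phi(\delta_{1/\eta}u).$$
Then $\mathrm{Op}_h(k_\eta)=\mathrm{Op}_{h\eta}(k_1)$. Taylor's formula gives
$$f(\Phi(x,v))=\sum_{j<J}\frac{(v\cdot X)^jf(x)}{j!}+\int_0^1\frac{(1-t)^{J-1}}{(J-1)!}\big((v\cdot X)^Jf\big)(\Phi(x,tv))\,dt.$$
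For $v=\delta_{h\eta}u$, the operator $(v\cdot X)^j$ is a sum of terms $u^\beta\eta^{[\beta]}(B_\beta)_h$, with $[\beta]\ge j$ and $B_\beta$ of weight $[\beta]$. The cutoff $\chi(\delta_{h\eta}u)$ changes the moments of $\phi$ by $O((h\eta)^\infty)$. Composition with $\Phi(\cdot,tv)$ is uniformly bounded in $L^2$.

By Lemma 1, it follows that $\mathrm{Op}_h(k_\eta)-\varphi=O(\eta^J)$ as a map $\mathcal H^{rJ}\to L^2$. Write $\psi=\psi\psi_1$ with $\psi_1\in C_c^\infty$, and use $\|\psi_1(P_h)\|_1=O(h^{-D})$. This gives
$$F(h)=\operatorname{Tr}\big(\mathrm{Op}_h(k_\eta)B_h\psi(P_h)\big)+O(h^{-D}\eta^J).$$

*Step 2: regularization.* Each seminorm of $k_\eta$ is $O(\eta^{-C})$. By Lemma 2, $\|\mathrm{Op}_h(k_\eta)B_h\|_1=O(h^{-D}\eta^{-C})$. So we may replace $\psi(P_h)$ by the combination in Lemma 5, with an error $O(h^{-D}\eta^{J-C})$.

*Step 3: a parametrix for the regularized operator.* Put $P_\eta^{(j)}=P^{(j)}+\eta L^{(j)}$. For $k\in\mathcal S$, define
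$$k^{0}=k\cdot(\widehat P_\eta-z)^{-1},\qquad k^{j}=-\Big(\sum_{i<j}k^{i}\cdot P_\eta^{(j-i)}\Big)\cdot(\widehat P_\eta-z)^{-1}.$$
Fix an integer $J'>K+D+Q_1$. By Lemmas 2 and 4, in trace norm,
$$\sum_{j<J'}h^j\,\mathrm{Op}_h(k^{j})(P_{h,\eta}-z)=\mathrm{Op}_h(k)+O\big(h^K(\eta|\operatorname{Im}z|)^{-C}\|k\|_{\mathcal S}\big).$$
This is an identity of smoothing operators, so it holds on the domain of $P_{h,\eta}$. Multiply on the right by $(P_{h,\eta}-z)^{-1}$, integrate as in (6), and apply Lemma 3. We obtain
$$\operatorname{Tr}\big(\mathrm{Op}_h(k)\psi(P_{h,\eta})\big)\in V_K+O(h^K\eta^{-C}\|k\|_{\mathcal S}).$$

Expand $\mathrm{Op}_h(k_\eta)B_h$ by Lemma 2, and apply this estimate with the parameters $\eta,2\eta,\dots,J\eta$. Together with Steps 1 and 2, this gives $g_\eta\in V_K$ such that
$$F(h)=g_\eta(h)+O\big(h^K\eta^{-C}+h^{-D}\eta^{J-C}\big).\tag{7}$$

*Step 4: removing $\eta$.* Choose $K_1<K_2<K$, both larger than every exponent occurring in $V_K$. For large $j$, take $\eta=2^{-j(K-K_2)/C}$. If $J$ is fixed large enough, (7) gives $g_j\in V_K$ with
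$$F-g_j=O(2^{-jK_2})\quad\text{on }[2^{-j-2},2^{-j}].$$
Thus $g_{j+1}-g_j=O(2^{-jK_2})$ on $[2^{-j-2},2^{-j-1}]$.

The space $V_K$ is finite-dimensional and invariant under dilations. Equivalence of norms on it gives
$$|(g_{j+1}-g_j)(h)|\le C'\,2^{-jK_2}(2^jh)^{K_1}\qquad(h\ge2^{-j-2}).$$
These bounds are summable in $j$. So $g_j$ converges to some $g\in V_K$, and $F-g=O(h^{K_2})$. Since $K$ is arbitrary, $F$ has a full expansion.

Finally, for each $h$ the trace is a continuous linear functional of $\psi$. The coefficients are, successively, pointwise limits of such functionals. The Banach–Steinhaus theorem gives the last assertion, first for the coefficients and then for the normalized remainders. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Choose $\psi\in C_c^\infty(0,\infty)$ with $\int\psi(t)\,dt/t=1$, and put $\psi_z(t)=t^{-z}\psi(t)$. For large $\operatorname{Re}z$,
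$$\operatorname{Tr}(BP^{-z})=m\int_0^\infty h^{mz-b}\operatorname{Tr}(B_h\psi_z(P_h))\,\frac{dh}h .$$
The integrand vanishes for large $h$. So the part $h\ge1$ is entire and bounded in vertical strips.

On $(0,1]$, insert Proposition 6. The term $h^\alpha\log^ih$ contributes
$$\frac{(-1)^i\,i!\,m\,c_{\alpha i}(\psi_z)}{(mz-b+\alpha)^{i+1}}.$$
The numerator is entire, and the remainders are holomorphic in arbitrarily large right half-planes. All these functions grow polynomially in strips, because $\|\psi_z\|_{C^l}$ does.

The heat expansion follows by shifting the contour in
$$\frac1{2\pi i}\int\Gamma(z)\operatorname{Tr}(BP^{-z})\,t^{-z}\,dz$$
and adding the constant contribution of $\ker P$. ∎

**Proof of Theorem B.** The ordinary order of $P$ is at most $m$, so min–max gives $N(\lambda)\ge c\lambda^{n/m}$ for large $\lambda$. Hence the abscissa of convergence $\gamma$ of $\zeta$ is at least $n/m$. By Landau's theorem on Dirichlet series with positive coefficients, $\gamma$ is a pole, so it is rational. Define $q$ by
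$$\lambda^\gamma q(\log\lambda)=\operatorname*{Res}_{z=\gamma}\frac{\lambda^z\zeta(z)}z.$$

Let $\theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\theta_\varepsilon(t)=\theta((t-1)/\varepsilon)$. Its Mellin transform is $1/z+O(\varepsilon)$ near $\gamma$. In closed vertical strips in $\operatorname{Re}z>0$, it is $O(\varepsilon^{-l}|z|^{-l-1})$ for every $l$.

Shift the Mellin inversion contour to $\operatorname{Re}z=\gamma'$, slightly to the left of $\gamma$. By Theorem A, for some $l$,
$$\operatorname{Tr}\theta_\varepsilon(P/\lambda)=\lambda^\gamma q(\log\lambda)+O\big(\varepsilon\lambda^\gamma\log^\kappa\lambda+\varepsilon^{-l}\lambda^{\gamma'}\big).$$
The left side lies between $N(\lambda)$ and $N((1+\varepsilon)\lambda)$. Taking $\varepsilon$ to be a small negative power of $\lambda$ proves the asymptotic formula.

Let $P'$, of order $m'$, be another such operator, on a bundle $E'$. Choose an isometric embedding $\iota$ of $E$ into a direct sum of copies of $E'$. Lemma 1, applied to $\iota^*P'^{\,2m}\iota$, gives
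$$\|P'^{\,m}\iota u\|\le C\|(1+P)^{m'}u\|.$$
By min–max, $N_P(\lambda^m)\le CN_{P'}(C\lambda^{m'})$ for large $\lambda$. By symmetry, $m\gamma$ and $\deg q$ are the same for both operators. ∎

## 7. Proof of Theorem C

We show that a localized trace of a propagator decays over a long time interval. The tool is a positive commutator with a local Euler field. It plays the role of microhyperbolicity in Ivrii's work [Iv].

Put $\sigma=1-1/r$ in case (i) and $\sigma=0$ in case (ii). Set
$$\hbar=h^{1-\sigma},\qquad\mathcal N=N(h^{-m}),\qquad\langle s\rangle=1+|s|.$$

**Proposition 7.** *For every $j$ there are an integer $p\ge1$, a number $t_0>0$, and an open interval $I\subset(0,1)$ containing $1/2$, with the following property. If $H=1-R^p$ and $\theta\in C_c^\infty(I)$, then for small $h$,*
$$|\operatorname{Tr}(\theta(H)e^{isH})|\le C\,\mathcal N\langle s\rangle^{-j}\qquad(|s|\le t_0/\hbar).$$

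### 7.1 An abstract lemma

Let $\mathcal A$ be skew-adjoint, and write $\mathfrak dT=[T,\mathcal A]$. Commutators are understood as forms on $\operatorname{Dom}\mathcal A$ that extend to bounded operators. The following is a trace version of the method of Jensen, Mourre and Perry [JMP].

**Lemma 8.** *Let $S$ be self-adjoint. Suppose that $\|\mathfrak d^kS\|\le C_0$ and $\|\mathfrak d^kT\|_1\le1$ for $0\le k\le j+3$, and that*
$$\mathfrak dS+(S-\tfrac12)^2\ge c>0.$$
*If $f$ is smooth and supported in $|t-\frac12|<\sqrt c/4$, then $|\operatorname{Tr}(Tf(S)e^{isS})|\le C\langle s\rangle^{-j}$, where $C$ depends only on $f,j,c,C_0$.*

*Proof.* Put $S_y=\sum_{k\le j+2}(-iy)^k\mathfrak d^kS/k!$, and define $T_y$ in the same way. Let $\operatorname{Im}z>0$, $|z-\frac12|\le\sqrt c/4$ and $0\le y\le y_0$, with $y_0$ small.

Let $\|u\|=1$ and $v=(S_y-z)u$. If $\|v\|\le\sqrt c/8$, then $\|(S-\frac12)u\|\le\sqrt c/2$, and so $\langle(\mathfrak dS)u,u\rangle\ge3c/4$. Taking the imaginary part of $\langle v,u\rangle$ then gives $\|v\|\ge cy/2+\operatorname{Im}z$. The same argument applies to the adjoint. Hence $G_y=(S_y-z)^{-1}$ exists, and $\|G_y\|\le C/(y+\operatorname{Im}z)$.

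We have $(\partial_y+i\mathfrak d)S_y=O(y^{j+2})$ in norm and $(\partial_y+i\mathfrak d)T_y=O(y^{j+2})$ in trace norm. Since $\partial_y+i\mathfrak d$ is a derivation,
$$\|(\partial_y+i\mathfrak d)(T_yG_y^k)\|_1\le Cy^{j+2}y^{-k-1}\le C\qquad(1\le k\le j+1).$$

If $W$ and $\mathfrak dW$ are trace class, then $\operatorname{Tr}\mathfrak dW=0$. To see this, take traces in
$$e^{-\mathcal A}We^{\mathcal A}-W=\int_0^1e^{-t\mathcal A}(\mathfrak dW)e^{t\mathcal A}\,dt.$$
Thus $\partial_y\operatorname{Tr}(T_yG_y^k)$ is bounded. Integrating from $0$ to $y_0$ gives $|\operatorname{Tr}(T(S-z)^{-k})|\le C$ for $k\le j+1$. Using $T^*$ gives the same bound for $\operatorname{Im}z<0$.

By Stieltjes inversion, on the stated interval the measure $f\mapsto\operatorname{Tr}(Tf(S))$ has a density that is bounded together with its first $j$ derivatives. Integration by parts finishes the proof. ∎

### 7.2 An algebra of operators

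Call a family of functions $f$, depending on $h$ and possibly on other parameters, *slow* if $|X^\alpha f|\le C_\alpha h^{-\sigma|\alpha|}$ in each chart. Then $[h^{w_j}X_j,f]$ is $\hbar$ times a slow function. Moreover,
$$\|f\|_{\mathcal H^s\to\mathcal H^s}\le C_s\sup|f|+O(\hbar),\tag{8}$$
with $C_s$ independent of $f$. For $s\in m\mathbb N_0$ this follows from Leibniz's rule and Lemma 1. Duality and interpolation give it for all $s$.

Let $\mathcal W^b$ consist of the families of operators $W$ such that
$$\operatorname{ad}_{f_1}\cdots\operatorname{ad}_{f_k}W=O(\hbar^k):\mathcal H^{s+b-k}\to\mathcal H^s$$
for all $s$, all $k\ge0$, and all scalar slow $f_1,\dots,f_k$. Call a family *negligible* if it is $O(h^\infty)$ between any two spaces $\mathcal H^s$. Such a family is also $O(h^\infty)$ in trace norm. We have:

* $\mathcal W^a\mathcal W^b\subset\mathcal W^{a+b}$, by Leibniz's rule.
* $\sum_{|\alpha|\le b}c_\alpha X_h^\alpha\in\mathcal W^b$, where $X_h^\alpha=h^{|\alpha|}X^\alpha$ and the $c_\alpha$ are slow matrices supported in a fixed compact subset of a chart.
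* $R\in\mathcal W^{-m}$, by iterating $[f,R]=-R[f,P_h]R$.
* If $f,g,\omega$ are slow with $\omega f=f$ and $\omega g=0$, then $fWg$ is negligible for $W\in\mathcal W^b$. Indeed, $fWg=f(\operatorname{ad}_\omega^kW)g$ for every $k$.

We call the last property *pseudolocality*.

### 7.3 Local dilations

Fix $x\in M$. In case (ii), use the coordinates $y$ and the field $A$ from the definition. In case (i), use the coordinates in (3) and $A=\sum w_ky_k\partial_{y_k}$. Let $|y|$ be a homogeneous norm, smooth away from $0$, with $A|y|=|y|$.

On a ball $|y|\le\varepsilon_0h^\sigma$, we claim that
$$[X_{j,h},A]=w_jX_{j,h}+\sum_kc_{jk}X_{k,h},\qquad c_{jk}\text{ slow},\quad|c_{jk}|\le C|y|h^{-\sigma}.\tag{9}$$
We also claim that on this ball $A$ preserves slow functions, and fixed smooth functions of $\delta_{h^{-\sigma}}y$ are slow. In case (ii) all this is immediate, with $c_{jk}=0$.

In case (i), write $X_j=\sum b_{jk}\partial_{y_k}$. The matrix $b$ is the identity at $0$, and by (3) its entry $b_{jk}$ has order $\ge w_k-w_j$. By Cramer's rule, the same holds for $b^{-1}$. In particular, $A=\sum a_kX_k$ with $a_k$ of order $\ge w_k$. A function of order $\ge e$ is $h^{\sigma e}$ times a slow function on the ball. This proves the last two claims.

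Next,
$$[X_j,A]-w_jX_j=\sum_k\big((w_k-w_j)b_{jk}-Ab_{jk}\big)\partial_{y_k}=\sum_k\tilde c_{jk}X_k,$$
where $\tilde c_{jk}$ has order $\ge\max(1,w_k-w_j+1)$. We have $c_{jk}=h^{w_j-w_k}\tilde c_{jk}$. So (9) follows from
$$\sigma(e+1)\ge e\qquad(0\le e\le r-1).$$
This inequality is the reason for the choice of $\sigma$. In case (i), all these bounds are uniform in $x$.

### 7.4 Proof of Proposition 7

Let $\rho=\varepsilon h^\sigma$, with $\varepsilon$ small and chosen below. Fix a smooth profile $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\vartheta'<0$ on $(1,2)$. From now on write
$$\chi_a=\vartheta\big(|y|/(a\rho)\big),\qquad\chi=\chi_1.$$
Let $\varphi$ be a slow function supported in $|y|\le\rho/32$.

Let $\mathcal A=\chi_{16}A+\frac12\operatorname{div}(\chi_{16}A)$, acting componentwise in a unitary trivialization. It generates a unitary group that preserves smooth sections.

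Fix an integer $p_0>\gamma$. Then fix $p$ with $mp-(j+3)(r-1)\ge2mp_0$. We shall apply Lemma 8 to
$$S=\chi H\chi,\qquad T=\varphi R^p\chi.$$

**Step 1: bounds on commutators.** By (9), $\chi_4\mathfrak d^kP_h\in\mathcal W^{m+k(r-1)}$. Without the cutoff, $\mathfrak d^kP_h$ lies in $h^{-C}\mathcal W^C$ for some $C$.

Let $f$ be slow and supported in $\operatorname{supp}\chi$. Expand $\mathfrak d^k(fR^p\chi)$ using $\mathfrak dR=-R(\mathfrak dP_h)R$. In each term, working from left to right, pseudolocality lets us insert $\chi_4$ before each factor $\mathfrak d^{k'}P_h$, with negligible error. The result is a finite sum of terms $f'Wf''$, where $f',f''$ are slow and supported in $\operatorname{supp}\chi$, and $W\in\mathcal W^{-mp+k(r-1)}$.

For $k\le j+3$, the operator $R^{-p_0}WR^{-p_0}$ is bounded. Therefore
$$\|\mathfrak d^kS\|\le C,\qquad\|\mathfrak d^kT\|_1\le C\mathcal N_x,\qquad \mathcal N_x:=\|\chi_2R^{p_0}\|_{\rm HS}^2+\operatorname{vol}(\operatorname{supp}\chi).$$
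The volume term absorbs the negligible errors.

**Step 2: positivity.** Write $P_h=\sum h^{m-|\alpha|}a_\alpha X_h^\alpha$. Since $|Aa_\alpha|\le C|y|$, (9) gives
$$\chi_4(\mathfrak dP_h-mP_h)=\sum_{|\alpha|\le m+r-1}c_\alpha X_h^\alpha.$$
Here the $c_\alpha$ are slow and $\sup|c_\alpha|\le C\varepsilon+O_\varepsilon(\hbar)$, with $C$ independent of $\varepsilon$.

We have $\mathfrak dH=\sum_{k=1}^pR^k(\mathfrak dP_h)R^{p+1-k}$. Also $\mathfrak d\chi=g$, where $g=-A\chi\ge0$. By (8) and pseudolocality, in operator norm,
$$\mathfrak dS+(S-\tfrac12)^2=\Sigma(y,R)+O(\varepsilon)+O_\varepsilon(\hbar),$$
where
$$\Sigma(y,t)=mp\,\chi^2t^p(1-t)+2g\chi(1-t^p)+\big(\chi^2(1-t^p)-\tfrac12\big)^2.$$
The order of the factors in $\Sigma(y,R)$ matters only up to $O_\varepsilon(\hbar)$.

For $t\in[0,1]$ the three terms are nonnegative, and they never vanish together. Indeed, if the last vanishes, then $\chi>0$ and $t<1$. If the first also vanishes, then $t=0$ and $\chi^2=1/2$. But then $g>0$, so the second term is positive. By compactness, $\Sigma\ge3c$, where $c\in(0,1)$ depends only on $m,p,\vartheta$.

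The coefficients of $\Sigma$ are fixed functions of $|y|/\rho$. Take a fine finite partition $\sum\omega_k^2=1$ in this variable, and freeze the coefficients at points $y_k\in\operatorname{supp}\omega_k$. Then $\Sigma(y,R)$ differs from $\sum\omega_k\Sigma(y_k,R)\omega_k\ge3c$ by at most $c+O_\varepsilon(\hbar)$ in norm.

Fixing $\varepsilon$ small and then taking $h$ small, we get $\mathfrak dS+(S-\frac12)^2\ge c$.

Let $I=\{|t-\frac12|<\sqrt c/4\}$ and $f(t)=\theta(t)/(1-t)$. Lemma 8 gives
$$|\operatorname{Tr}(Tf(S)e^{isS})|\le C\mathcal N_x\langle s\rangle^{-j}.\tag{10}$$

**Step 3: comparison with $H$.** We use exponential weights in the manner of Combes and Thomas. Let $\omega=\chi_{1/8}$, so that $\|\operatorname{ad}_\omega^kH\|\le C_k\hbar^k$. Let $a=J\log(1/h)$, with $J$ arbitrary.

Expand $e^{a\omega}He^{-a\omega}$ by Taylor's formula in $a$. The remainder of order $k$ is at most $C_k(a\hbar)^ke^a$, which is $o(a\hbar)$ if $k$ is large. Hence, for small $h$,
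$$\|e^{a\omega}He^{-a\omega}-H\|\le(C_1+1)a\hbar.$$
Put $t_0=1/(4C_1+4)$, which does not depend on $J$. For $|s|\le2t_0/\hbar$ we obtain $\|e^{a\omega}e^{isH}e^{-a\omega}\|\le e^{a/2}$. Thus
$$\|\chi_{1/16}\,e^{isH}(1-\chi_{1/4})\|\le e^{-a/2}=h^{J/2}.$$

Also, $\chi_{1/4}(H-S)=\chi_{1/4}H(1-\chi)$ is negligible. Duhamel's formula now gives
$$\chi_{1/16}(e^{isH}-e^{isS})=O(h^\infty)\qquad(|s|\le2t_0/\hbar).$$
By Fourier inversion of $f$, the same estimate holds for $\chi_{1/16}(f(H)e^{isH}-f(S)e^{isS})$ when $|s|\le t_0/\hbar$.

Both $\varphi R^p$ and $T$ equal $\varphi R^p\chi_{1/16}$ up to negligible errors, and $R^pf(H)=\theta(H)$. So (10) yields
$$|\operatorname{Tr}(\varphi\,\theta(H)e^{isH})|\le C\mathcal N_x\langle s\rangle^{-j}\qquad(|s|\le t_0/\hbar).$$

**Step 4: summation.** In case (ii), $\rho$ does not depend on $h$, and we sum over a finite partition of unity.

In case (i), all constants are uniform in $x$. The sets $\{|y|<\rho\}$ are comparable to the balls of a quasi-metric and have volume comparable to $\rho^Q$ [NSW]. Take as centres a maximal $c'\rho$-separated set, with $c'$ small. The balls of radius $\rho/64$ then cover $M$, and those of radius $4\rho$ have bounded overlap. Dividing the functions $\chi_{1/64}$ by their sum gives a slow partition of unity.

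In both cases,
$$\sum_x\mathcal N_x\le C(\operatorname{Tr}R^{2p_0}+1)\le C\mathcal N$$
by Theorem B. This proves Proposition 7. ∎

### 7.5 The Tauberian step

Fix $a\ge2$ such that $-a$ is not a pole of $\zeta$. Fix $l$ with $|\zeta(-a+iy)|\le C\langle y\rangle^{l-2}$. Let $G(\lambda)$ be the sum of the residues of $\lambda^z\zeta(z)/z$ in $\operatorname{Re}z>-a$.

Let $\psi\in C_c^\infty[0,\infty)$ be constant near $0$, with Mellin transform $\mathcal M\psi$. Mellin inversion gives
$$\operatorname{Tr}\psi(P_h)=\psi(0)\dim\ker P+\sum_{\operatorname{Re}z>-a}\operatorname{Res}\big(\mathcal M\psi(z)\,h^{-mz}\zeta(z)\big)+O(h^2).\tag{11}$$
If $\psi$ is supported in a fixed compact subset of $(0,\infty)$, the error is $O(h^2\|\psi\|_{C^l})$, and the sum of residues equals $\int\psi(h^m\lambda)\,dG(\lambda)$. This last equality also holds for bounded measurable $\psi$ with such support.

Apply Proposition 7 with $j=l+4$, taking $0\le\theta\le1$ and $\theta=1$ near $1/2$. Write $H=\Psi(P_h)$ with $\Psi(t)=1-(1+t)^{-p}$, and put $t_*=\Psi^{-1}(1/2)$. Define measures by
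$$\mu(f)=\operatorname{Tr}\,(\theta f)(H),\qquad\mu_0(f)=\int(\theta f)(\Psi(h^m\lambda))\,dG(\lambda).$$
The measure $\mu$ is positive. The measure $\mu_0$ has a smooth density, which is $O(\mathcal N)$ together with each of its derivatives. By (11) and Proposition 7, for $|s|\le t_0/\hbar$,
$$|\hat\mu(s)-\hat\mu_0(s)|\le C\min\big(h^2\langle s\rangle^l,\ \mathcal N\langle s\rangle^{-l-4}\big)\le Ch\mathcal N\langle s\rangle^{-2}.$$

Choose a Schwartz function $\beta\ge0$ of integral $1$, positive on $[-1,1]$, whose Fourier transform is supported in $[-t_0,t_0]$. Put $\beta_\hbar=\hbar^{-1}\beta(\cdot/\hbar)$. Then
$$\|\beta_\hbar*(\mu-\mu_0)\|_\infty\le Ch\mathcal N.$$
In particular, $\beta_\hbar*\mu=O(\mathcal N)$. By positivity, $\mu$ gives mass $O(\hbar\mathcal N)$ to every interval of length $\hbar$, and the same is true of $|\mu_0|$.

Convolution with $\beta_\hbar$ therefore changes the mass of $[0,1/2]$ by $O(\hbar\mathcal N)$, for either measure. Hence
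$$\mu([0,\tfrac12])=\mu_0([0,\tfrac12])+O(\hbar\mathcal N).$$

Add to this the formula (11) for the smooth function $(1-\theta\circ\Psi)1_{[0,t_*]}$. Its Mellin transform and that of $(\theta\circ\Psi)1_{[0,t_*]}$ add up to $t_*^z/z$. Constants are absorbed in the error, since $\hbar\mathcal N\ge ch^{1-n}\ge c$. We conclude that
$$N(t_*h^{-m})=G(t_*h^{-m})+O(\hbar\mathcal N).$$

In case (ii), $\hbar=h$, and the poles to the left of $\gamma-1/m$ contribute $o(h\mathcal N)$. This proves C(ii).

In case (i), $\hbar=h^{1/r}$, and the poles of $\zeta$ are simple and lie in $(Q-\mathbb N_0)/m$. There are at least $ch^{-Q}$ bump sections with profile $\vartheta(|y|/h)$ and disjoint supports, each with Rayleigh quotient $O(h^{-m})$. So $\gamma=Q/m$ and the leading coefficient is positive. This proves C(i). ∎
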